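\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innerthm}{Theorem}
\newenvironment{introthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\err}{err}

\begin{document}

\title[Stable commutator length for tree actions]{Stable commutator length for tree actions: rationality and its limits}
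\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a positive and a negative result on the rationality of stable commutator length (scl) in groups acting on trees.

First, scl is piecewise rational linear whenever the edge stabilizers are commensurable and scl vanishes on the vertex stabilizers. This removes the centrality hypothesis from a theorem of Chen. It covers every group acting on a locally finite tree with amenable stabilizers.

Second, commensurability cannot be removed, even for finite trees of finitely generated free abelian groups. In one such group scl is not computable and takes every sufficiently large right-computable value. We also find right-angled Artin groups in which scl takes irrational values.

It follows that the non-negative right-computable numbers are exactly the values of scl in finitely presented groups, and exactly the simplicial volumes of closed oriented $4$--manifolds. This answers questions of Calegari and of Heuer and L\"oh.
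\end{abstract}

\maketitle

\section{Introduction}

Most exact calculations of stable commutator length go back to Calegari's theorem \cite{Cal:free} that in a free group it is the value of a linear programming problem. Clay, Forester and Louwsma \cite[Theorem 1.1]{CFL} obtained the same conclusion for elements of alternating $t$--shape in the Baumslag--Solitar groups $BS(m,\ell)$, and deduced that scl is computable and rational for these elements. Free products and amalgams of free abelian groups were treated in \cite{Cal:sails,Susse}.

The strongest result of this kind that we know is due to Chen \cite{Chen}. He showed that scl is piecewise rational linear in the fundamental group of a graph of groups, provided that scl vanishes on the vertex groups and that the images of the edge groups in each vertex group are \emph{central} and \emph{mutually commensurable}. This includes all elements of all Baumslag--Solitar groups.

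The statement one would like is that the conditions on the edge groups are unnecessary, at least when the vertex groups are abelian. We settle both conditions. Centrality is unnecessary. Without commensurability, rationality and computability both fail.

\subsection*{Commensurable edge stabilizers}

All actions on trees in this paper are simplicial and without inversions.

\begin{introthm}{\ref{thm:rational}}[Rationality theorem]
Suppose $G$ acts on a tree, any two edge stabilizers are commensurable, and $\scl$ vanishes on each vertex stabilizer. Then $\scl$ is piecewise rational linear on $G$. Every finite value $\scl(g)$ is the value of a finite-dimensional rational linear programming problem, and so is rational.
\end{introthm}

Chen's hypotheses imply these. The theorem also applies to any amalgam of amenable groups over a finite subgroup, and to any group acting on a locally finite tree with amenable stabilizers. In particular it applies to every finitely generated group quasi-isometric to a Baumslag--Solitar group: such a group is amenable or, by \cite{MSW}, is a graph of two-ended groups. For scl relative to the vertex stabilizers we need no assumption on those groups (Theorem~\ref{thm:lp}). In this generality the vertex groups may have unsolvable word problem, and we do not claim an algorithm for writing the linear program down.

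As in \cite{CFL,Chen}, the difficulty is that surfaces carry an infinite amount of winding data. Chen controls it through a stability property of virtual isomorphisms of abelian groups. We use a shadowing lemma along the axis of a hyperbolic element, adapted from Willis's theory of tidy subgroups \cite{Willis,Moller}.

\subsection*{Trees of free abelian groups}

Let $A$ be a finitely generated free abelian group with subgroups $B_1,\dots,B_k$. We call
\begin{equation}\label{eq:star}
\langle\, A,t_1,\dots,t_k \mid [t_j,b]=1 \text{ for } b\in B_j \,\rangle
\end{equation}
a \emph{star group}. It is a finite tree of free abelian groups, and it is a CAT(0) group. If each $B_j$ is spanned by part of a fixed basis of $A$, it is a right-angled Artin group.

\begin{introthm}{\ref{thm:raag}}
There is a right-angled Artin group containing an element whose $\scl$ is a quadratic irrational, and one containing an element whose $\scl$ is transcendental.
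\end{introthm}

This gives a negative answer to a question recorded by Soroko \cite[Question 2.2]{Soroko}. The earlier irrational values in finitely presented groups that we know of \cite{Zhuang,Cal:scl,FFL,HL:trans} come from rotation numbers. Ours come from random walks.

A real number $\alpha$ is \emph{right-computable} if the set of rationals greater than $\alpha$ is recursively enumerable. Heuer \cite{Heuer} showed that the finite values of scl in recursively presented groups are exactly the non-negative right-computable numbers, and left the finitely presented case open. It turns out that one star group already realizes all of these numbers beyond a certain point.

\begin{introthm}{\ref{thm:spectrum}}[Spectrum theorem]
There are a star group $G$ and a number $\alpha_0$ such that every right-computable $\alpha\geq\alpha_0$ equals $\scl(g)$ for some $g\in[G,G]$. No algorithm computes $\scl$ on $[G,G]$ to within an error of $1$.
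\end{introthm}

\begin{introthm}{\ref{thm:classification}}
For a real number $\alpha\geq0$ the following are equivalent:
\begin{enumerate}
\item $\alpha$ is right-computable;
\item $\alpha$ is the $\scl$ of an element of a finitely presented group;
\item $\alpha$ is the $\scl$ of an element of a $\mathrm{CAT}(0)$ group;
\item $\alpha$ is the simplicial volume of a closed connected oriented $4$--manifold.
\end{enumerate}
\end{introthm}

The equivalence of (1) and (2) answers Calegari's question of which numbers occur as scl in finitely presented groups \cite[Question 5.47]{Cal:scl}. The equivalence of (1) and (4) answers \cite[Question 1.1]{HL:trans}. Heuer and L\"oh had proved that (4) implies (1), and had realized all non-negative rationals and certain transcendental numbers \cite{HL,HL:trans}.

Finite combinatorial problems have been encoded in scl before \cite{Brantner,CH}. Here we encode an infinite linear program, whose constraints are able to check the solutions of a Diophantine equation. Our examples contain large abelian subgroups, and we prove nothing about hyperbolic groups.

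\section{Preliminaries}

\subsection*{Stable commutator length}

Our reference is \cite[Chapter 2]{Cal:scl}. A \emph{chain} is a finite real linear combination of elements of $G$, where $g^n$ is identified with $ng$ and conjugate elements are identified. Let $c=\sum r_ig_i$ with $r_i\geq0$ rational. An \emph{admissible surface of degree $n$} for $c$ is a compact oriented surface $S$, mapped to a $K(G,1)$, whose boundary wraps around the loops $g_i$ with total degrees $nr_i$. Then
\[ \scl(c)=\inf_S \frac{-\chi^-(S)}{2n}, \]
where $\chi^-$ is the Euler characteristic with disks and spheres discarded. One may require every boundary component to wrap positively.

The function scl extends to a seminorm on null-homologous real chains, and is infinite on other chains. It is \emph{piecewise rational linear} if it is so on every finite-dimensional rational subspace of null-homologous chains. It does not increase under homomorphisms, and it vanishes on amenable groups. We have $\scl(gh-g-h)\leq 1/2$, and $\scl(gh-g-h)=0$ when $g$ and $h$ commute.

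We need two formulas, \cite[Theorem 2.101 and Corollary 2.81]{Cal:scl}; see also \cite[Section 2]{CH}. If $g_0,\dots,g_k\in G$ have infinite order and $F$ is free on $u_1,\dots,u_k$, then
\begin{equation}\label{eq:self}
\scl_{G*F}\bigl(g_0\,u_1g_1u_1^{-1}\cdots u_kg_ku_k^{-1}\bigr)=\scl_G(g_0+\dots+g_k)+\tfrac k2 .
\end{equation}
If $H$ is normal of finite index in $G$ and $h\in H$, then
\begin{equation}\label{eq:index}
\scl_G(h)=\frac1{[G:H]}\,\scl_H\Bigl(\sum_{fH\in G/H} fhf^{-1}\Bigr).
\end{equation}

We write $\N=\{0,1,2,\dots\}$. \emph{Dickson's lemma} says that every subset of $\N^k$ has finitely many minimal elements in the coordinatewise order.

\subsection*{Relative stable commutator length}

Let $G$ act on a tree $T$. Define $\scl_T(c)$ to be the infimum of $\scl(c+c')$ over all chains $c'$ of elliptic elements. We use the following facts from \cite[Sections 2.2 and 2.3]{Chen}.
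\begin{itemize}
\item $\scl_T$ is a seminorm, with $\infty$ allowed as a value, and it vanishes on elliptic elements.
\item For rational $c$ it is the infimum of $-\chi^-(S)/2n$ over \emph{relative} admissible surfaces, which may have extra boundary components representing elliptic elements.
\item If scl vanishes on the vertex stabilizers, then $\scl_T(c)=\scl(c)$ for every null-homologous $c$.
\end{itemize}

\subsection*{Star groups}

The group \eqref{eq:star} is obtained by amalgamating each $B_j\times\langle t_j\rangle$ with $A$ along $B_j$. Take a flat torus with fundamental group $A$. For each $j$, attach the product of an interval and a flat torus with fundamental group $B_j$, using the same local isometry at both ends. The result is compact and non-positively curved \cite[Chapter II.11]{BH}, so star groups are CAT(0). Taking $B_j=0$ shows that the free product of a star group with $\Z$ is a star group.

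\section{Surfaces and turn circuits}

This section puts the turn circuits of \cite{BCF,CFL} and the normal form of \cite{Chen} in a notation suited to an arbitrary tree.

Let $G$ act on $T$, and let $g_1,\dots,g_k$ be hyperbolic elements with translation lengths $|g_i|$. Choose a finite set $E$ of \emph{positions} and a permutation $\sigma$ of $E$ with cycles $E_1,\dots,E_k$. For each $p\in E$ choose an oriented edge $e_p$ of $T$ and a \emph{step} $h_p\in G$, so that
\begin{itemize}
\item $h_pe_{\sigma p}$ starts where $e_p$ ends, and is not the reverse $\bar e_p$ of $e_p$;
\item the product $h_ph_{\sigma p}\cdots$ taken once around $E_i$ is conjugate to $g_i$.
\end{itemize}
For example, let the $e_p$ run through a fundamental domain in the axis of $g_i$, with last step $g_i$ and all other steps trivial. In any case $|E_i|=|g_i|$.

\begin{definition}
A \emph{turn} is a triple $(p,\lambda,q)\in E\times G\times E$ with $\lambda e_q=\bar e_p$. Its \emph{dual} is $(q,\lambda^{-1},p)$. A \emph{circuit} is a cyclic sequence of turns $(p_j,\lambda_j,q_j)$, $1\leq j\leq l$, with $p_{j+1}=\sigma q_j$. Its \emph{holonomy} is
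\[ \lambda_1h_{q_1}\lambda_2h_{q_2}\cdots\lambda_lh_{q_l}, \]
which is defined up to conjugacy. A \emph{diagram} of degree $(n_1,\dots,n_k)$ is a finite family $D$ of circuits in which every turn occurs as often as its dual, and each $p\in E_i$ is the first entry of exactly $n_i$ turns. Let $d(D)$ be the number of circuits in $D$ with trivial holonomy.
\end{definition}

Since there are no inversions, no turn is its own dual. The element $\lambda_jh_{q_j}$ takes the initial vertex of $e_{p_{j+1}}$ to that of $e_{p_j}$, so every holonomy is elliptic.

\begin{lemma}\label{lem:diagram}
For rational $r_i\geq0$,
\[ \scl_T\Bigl(\sum r_ig_i\Bigr)=\frac14\sum r_i|g_i|-\frac12\sup\frac{d(D)}n, \]
where the supremum is over $n\geq1$ and diagrams $D$ of degree $(nr_1,\dots,nr_k)$.
\end{lemma}

\begin{proof}
Given $D$, take for each circuit a polygon with sides labeled $\lambda_1,h_{q_1},\dots,\lambda_l,h_{q_l}$. If the holonomy is trivial, the labels extend to a map of the polygon to a $K(G,1)$. Otherwise remove an open disk, and map the resulting annulus so that its new boundary represents the holonomy. Glue the sides belonging to dual turns in pairs. We get an oriented surface $S$ with
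\begin{equation}\label{eq:chi}
-\chi(S)=\frac n2\sum r_i|g_i|-d(D).
\end{equation}
A side labeled $h_q$ is followed in its polygon by a turn $(\sigma q,\lambda,q')$. This is glued to a turn $(q',\lambda^{-1},\sigma q)$, which is followed by a side labeled $h_{\sigma q}$. So the step sides join up into positive powers of the $g_i$, of total degrees $nr_i$. Every component of $S$ has such a boundary curve, so none is a disk or sphere. This proves the inequality $\leq$.

Conversely, let $S$ be a relative admissible surface of degree $n$ with positive boundary. Discard the components having no hyperbolic boundary. Map the universal cover of each remaining component equivariantly to $T$, sending hyperbolic boundary lines monotonically to axes and elliptic boundary lines to vertices. Make the map transverse to the midpoints of edges.

Label the points where the boundary lines cross midpoints, equivariantly, by pairs $(g,p)\in G\times E$, so that the edge crossed is $ge_p$ and the next label is $(gh_p,\sigma p)$. These points are joined in pairs by arcs of the preimage of the midpoints. The two ends $(g,p)$ and $(g',q)$ of an arc cross one edge in opposite directions. So the two sides of the arc determine the turn $(p,g^{-1}g',q)$ and its dual.

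Cut $S$ along the images of these $\frac n2\sum r_i|g_i|$ arcs, obtaining $S'$. The boundary components of $S'$ that meet the arcs form a diagram $D$ of the required degree. Each disk component of $S'$ gives a circuit with trivial holonomy, and the other components have $\chi\leq0$. Hence $\chi(S')\leq d(D)$, and $-\chi(S)$ is at least the right side of \eqref{eq:chi}.
\end{proof}

\section{Linear optimization}

In this section we assume that any two edge stabilizers are commensurable.

\subsection*{Shadowing}

Fix $p\in E$ and put $p_j=\sigma^jp$ for $j\in\Z$. Define $\gamma_0=1$, $\gamma_{j+1}=\gamma_jh_{p_j}$ and $f_j=\gamma_je_{p_j}$. The $f_j$ are the consecutive edges of an axis. Let $H[i,j]$ be the subgroup fixing $f_i,\dots,f_j$.

By commensurability the orbit $H[i,j]f_{j+1}$ is finite. It can only shrink as $i$ decreases, so it is eventually constant. Up to translation there are only finitely many pairs $(p,j)$. We may therefore fix $N$ such that, for all $p$ and $j$,
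\begin{equation}\label{eq:stable}
H[i,j]f_{j+1}=H[j-2N,j]f_{j+1}\quad\text{whenever } i\leq j-2N.
\end{equation}
Put $U_p=H[-N,N]$. It has finite index in the stabilizer of $e_p$. An \emph{altered step} at $p$ is any element of $U_ph_pU_{\sigma p}$.

The next lemma is a version for trees of the identity $(UgU)^n=Ug^nU$ for tidy subgroups \cite{Willis,Moller}.

\begin{lemma}\label{lem:shadow}
If $h_j'$ is an altered step at $p_j$ for $0\leq j<n$, then $h_0'\cdots h_{n-1}'\in U_p\gamma_nU_{p_n}$. If moreover $p\in E_i$ and $n=l|g_i|$ with $l\geq1$, then $w=h_0'\cdots h_{n-1}'$ has infinite order and $\scl_T(w-lg_i)=0$.
\end{lemma}

\begin{proof}
Let $V_j=\gamma_jU_{p_j}\gamma_j^{-1}=H[j-N,j+N]$. The product lies in $V_0V_1\cdots V_n\gamma_n$. Let $u\in V_j$ with $j\geq0$. By \eqref{eq:stable} there is $v\in H[-N,j+N]\subset V_0$ with $vf_{j+N+1}=uf_{j+N+1}$. Then $v^{-1}u\in H[j-N,j+N+1]\subset V_{j+1}$. Thus $V_j\subset V_0V_{j+1}$, and by induction $V_0V_1\cdots V_n=V_0V_n$. This proves the first assertion.

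For the second, put $\gamma=\gamma_n$, a conjugate of $g_i^l$. For each $j\geq1$ the first assertion gives $w^j=u\gamma^ju'$ with $u,u'\in U_p$. So $w^j$ moves $e_p$, and $w$ has infinite order. Also $w^j$ is conjugate to $\gamma^ju'u$, and $u'u$ is elliptic. Hence $j\scl_T(w-\gamma)\leq1/2$ for all $j$.
\end{proof}

\subsection*{The linear program}

Call turns $(p,\lambda,q)$ and $(p,\lambda',q)$ equivalent if $\lambda'\in U_p\lambda U_q$. For fixed $p,q$ the possible $\lambda$ form at most one coset of the stabilizer of $e_p$. So the set $\Theta$ of equivalence classes is finite. Duality induces an involution $\theta\mapsto\bar\theta$ of $\Theta$ without fixed points. Choose representatives $(p_\theta,\lambda_\theta,q_\theta)$ compatibly with it.

The \emph{turn graph} has vertex set $E$, and for each $\theta\in\Theta$ a directed edge from $p_\theta$ to $\sigma q_\theta$. A closed walk $\theta_1,\dots,\theta_l$ is a \emph{potential disk} if
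\[ \lambda_{\theta_1}h_1'\cdots\lambda_{\theta_l}h_l'=1 \]
for some altered steps $h_j'$ at $q_{\theta_j}$. A circuit with trivial holonomy projects to a potential disk: write each $\lambda_j$ as $u_j\lambda_{\theta_j}u_j'$, and absorb $u_j$ and $u_j'$ into the neighboring steps.

Each potential disk gives a non-zero vector in $\N^\Theta$ counting the edges it uses. Let $\delta_1,\dots,\delta_J$ be the minimal such vectors. There are finitely many by Dickson's lemma; compare \cite{Cal:sails,Chen:free,Chen}. For $r\in\R_{\geq0}^k$ let $P(r)$ be the set of $(t,y)\in\R_{\geq0}^J\times\R_{\geq0}^\Theta$ such that $y$ is a cycle in the turn graph and $x=y+\sum t_j\delta_j$ satisfies
\[ x_\theta=x_{\bar\theta}\quad(\theta\in\Theta),\qquad \sum_{\theta:\,p_\theta=p}x_\theta=r_i\quad(p\in E_i). \]
This is a compact polyhedron, possibly empty.

\begin{theorem}\label{thm:lp}
If the edge stabilizers are commensurable, then for rational $r_i\geq0$,
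\[ \scl_T\Bigl(\sum r_ig_i\Bigr)=\frac14\sum r_i|g_i|-\frac12\max\Bigl\{\sum t_j \Bigm| (t,y)\in P(r)\Bigr\}. \]
Both sides are infinite if $P(r)$ is empty.
\end{theorem}

\begin{proof}
Let $D$ be a diagram of degree $nr$. The vector of each circuit with trivial holonomy is some $\delta_j$ plus a non-negative cycle. Put these remainders and all the other circuits into $y$, and divide by $n$. This gives a point of $P(r)$ with $\sum t_j=d(D)/n$. Lemma \ref{lem:diagram} now gives the inequality $\geq$.

Conversely, let $(t,y)$ be a rational optimal point, and let $n$ clear its denominators. Take $nt_j$ copies of a potential disk with vector $\delta_j$, and decompose $ny$ into closed walks. Using the representatives $\lambda_\theta$, these walks form a diagram of degree $nr$.

Build a surface $S$ from this diagram as in Lemma \ref{lem:diagram}, with one change. On the polygons of the chosen potential disks, replace the steps by altered steps that make the holonomy trivial, and keep these polygons as disks. Each step labels a side of only one polygon and is not glued, so the alterations do not interfere with each other. We have
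\[ -\chi(S)\leq\frac n2\sum r_i|g_i|-n\sum t_j. \]
Apart from elliptic curves, $\partial S$ consists of elements $w$ as in Lemma \ref{lem:shadow}, and for each $i$ the corresponding integers $l$ add up to $nr_i$. That lemma shows that $S$ has no disk components and that
\[ n\scl_T\Bigl(\sum r_ig_i\Bigr)=\scl_T\Bigl(\sum w\Bigr)\leq\frac{-\chi(S)}2. \qedhere \]
\end{proof}

\begin{theorem}[Rationality theorem]\label{thm:rational}
Suppose $G$ acts on a tree, any two edge stabilizers are commensurable, and $\scl$ vanishes on each vertex stabilizer. Then $\scl$ is piecewise rational linear on $G$. Every finite value $\scl(g)$ is the value of a finite-dimensional rational linear programming problem, and so is rational.
\end{theorem}

\begin{proof}
On null-homologous chains we have $\scl=\scl_T$, which ignores elliptic terms. A finite-dimensional rational space of chains involves finitely many hyperbolic elements. List these and their inverses as $g_1,\dots,g_k$. After subdividing the space into finitely many rational cones, we can write its chains, modulo elliptic terms, as $\sum r_ig_i$ with $r\geq0$ a rational linear function on each cone.

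The program in Theorem \ref{thm:lp} has rational coefficients, and $r$ enters only on the right side of its constraints. So its value is a continuous, piecewise rational linear function of $r$ wherever it is feasible. The formula extends from rational to real chains by continuity.
\end{proof}

\begin{remark}
The proof of Theorem \ref{thm:lp} uses commensurability only for pairs of edges on the axis of a single $g_i$.
\end{remark}

\section{Packing problems in star groups}

We now drop commensurability. In this section we express scl of certain elements of star groups as the value of an infinite combinatorial problem.

Given a finite family of elements of an abelian group, a \emph{bag} is a non-empty subfamily with sum zero. A \emph{packing} is a collection of disjoint bags.

\begin{definition}
A \emph{packing problem} $\mathcal P$ consists of a finitely generated free abelian group $A\neq0$, subgroups $R_1,R_2,B_1,\dots,B_m$, and elements $a_i,a_i'\in A$ for $1\leq i\leq m$. A \emph{sample of size $n$} is a choice of $z_{ij}\in B_i$ for $1\leq i\leq m$ and $1\leq j\leq n$. It determines two families,
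\[ (a_i+z_{ij})\ \text{ in } A/R_1\qquad\text{and}\qquad(a_i'-z_{ij})\ \text{ in } A/R_2. \]
We call $i$ the \emph{type} of an entry and $z_{ij}$ its \emph{label}. The \emph{score} of the sample is the largest total number of bags in a packing of the first family and a packing of the second. Let $\val(\mathcal P)$ be the supremum of the score divided by $n$, over all samples.
\end{definition}

\begin{proposition}\label{prop:packing}
Let $F$ be free of rank $m+3$, and let
\[ G_0=\langle\, A,s_1,s_2,t_1,\dots,t_m\mid[s_1,R_1]=[s_2,R_2]=[t_i,B_i]=1\,\rangle. \]
The commutator subgroup of the star group $G=G_0*F$ contains an explicit element $w$ with
\[ \scl(w)=\tfrac12\bigl(4m+3-\val(\mathcal P)\bigr). \]
\end{proposition}

\begin{proof}
Regard $G_0$ as a graph of groups with a central vertex group $A$, two leaves $R_h\times\langle s_h\rangle$ attached along $R_h$, and $m$ loops with stable letters $t_i$. Let $T$ be its Bass--Serre tree and $v$ the central vertex with stabilizer $A$. Let $\varepsilon_h$ be the edge from $v$ to the vertex with stabilizer $R_h\times\langle s_h\rangle$, and let $\tau_i$ be the edge from $v$ to $t_iv$. These edges lie in distinct orbits and have stabilizers $R_h$ and $B_i$. Put
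\[ g_i=s_1\,a_i\,t_i\,s_2\,a_i'\,t_i^{-1}. \]
We use six positions $(i,1),\dots,(i,6)$ for $g_i$, with the following edges and steps.
\[
\begin{array}{c|cccccc}
l&1&2&3&4&5&6\\ \hline
e_{(i,l)}&\varepsilon_1&\bar\varepsilon_1&\tau_i&\varepsilon_2&\bar\varepsilon_2&\bar\tau_i\\
h_{(i,l)}&s_1&a_i&t_i&s_2&a_i't_i^{-1}&1
\end{array}
\]
Up to duality, the turns are $((j,1),\rho,(i,2))$ with $\rho\in R_1$, $((j,4),\rho,(i,5))$ with $\rho\in R_2$, and $((i,3),z,(i,6))$ with $z\in B_i$. So there are three kinds of circuit.

\smallskip
(a) Circuits made only of turns $((i,2),\rho,(j,1))$, or only of turns $((i,5),\rho,(j,4))$. The holonomy lies in $s_h^lR_h$ with $l\geq1$, and is never trivial.

(b) Circuits made of blocks $((j,1),\rho,(i,2)),\ ((i,3),z,(i,6))$, where the next block starts at $(i,1)$. The holonomy is the sum in $A$ of the terms $\rho+a_i+z$.

(c) Circuits made of blocks $((j,4),\rho,(i,5)),\ ((i,6),-z,(i,3))$, where the next block starts at $(i,4)$. Since $t_i$ commutes with $z$, the holonomy is the sum of the terms $\rho+a_i'-z$.
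\smallskip

In a diagram $D$ of degree $(n,\dots,n)$, the turns $((i,3),z,(i,6))$ form a sample of size $n$. The circuits with trivial holonomy give packings of its two families. So $d(D)$ is at most the score of this sample.

Conversely, take a sample and two packings. Arrange each bag into a circuit of kind (b) or (c), choosing the elements $\rho$ so that the holonomy is trivial. Make each unused entry into a circuit with one block. For each of these circuits, the duals of its $\rho$--turns, read in reverse order, form a circuit of kind (a). Together we have a diagram of degree $(n,\dots,n)$ in which $d(D)$ is at least the number of bags. By Lemma \ref{lem:diagram},
\[ \scl_T(g_1+\dots+g_m)=\tfrac12\bigl(3m-\val(\mathcal P)\bigr). \]

Choose non-zero $b,b'\in A$ with $b+b'=-\sum(a_i+a_i')$. The chain
\[ g_1+\dots+g_m+s_1^{-m}+s_2^{-m}+b+b' \]
is null-homologous over $\Z$, and its last four terms are elliptic. The vertex groups are abelian, so its scl is the number just computed. It has $m+4$ terms, all of infinite order, and \eqref{eq:self} produces $w$.
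\end{proof}

\section{Rules and irrational values}

\subsection*{Rules}

A \emph{measure} $\nu$ on $\Z^N$ will mean a finitely supported non-negative function. Its total mass is $|\nu|$. A \emph{rule} is an expression
\[ \{L_1,\dots,L_r\}\approx\{L_1',\dots,L_r'\}, \]
where the $L_j$ and $L_j'$ are affine maps $\Z^N\to\Z^d$. The \emph{error} of $\nu$ is
\[ \err(\nu)=\Bigl\|\sum_j(L_j)_*\nu-\sum_j(L_j')_*\nu\Bigr\|_1. \]
For any $\varphi\colon\Z^d\to[0,1]$ we have
\[ \Bigl|\int\sum_j\bigl(\varphi\circ L_j-\varphi\circ L_j'\bigr)\,d\nu\Bigr|\leq\err(\nu). \]
We refer to this as \emph{testing} the rule against $\varphi$.

Finitely many rules on $\Z^N$ can be combined into one, whose error is the sum of their errors. To do so, pad the maps with zeros and add a constant coordinate recording which rule each map came from. We do this without further comment.

\begin{definition}\label{def:determine}
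Let $k$ be one of the coordinates of $\Z^N$. A rule \emph{determines} $\beta\in[0,1]$ \emph{with constant} $C$ if the following hold.
\begin{enumerate}
\item[(a)] Every measure satisfies $\nu(k=1)\geq\beta|\nu|-C\err(\nu)$.
\item[(b)] There are rational probability measures $\nu_l$, supported where $k\in\{0,1\}$, with $\err(\nu_l)\to0$ and $\nu_l(k=1)\to\beta$.
\end{enumerate}
It does so \emph{boundedly} if the $\nu_l$ can be taken to be supported in $\N^N$ with $\int\|z\|_1\,d\nu_l$ bounded.
\end{definition}

\begin{proposition}\label{prop:rule}
Suppose a rule with $r$ maps on each side determines $\beta$ with constant $C$. Let $M\geq4Cr+2$ be an integer.
\begin{enumerate}
\item There are a star group $G$ and an explicit $w\in[G,G]$ with
\[ \scl(w)=\frac{7r+9}2-\frac{1-\beta}{2M}. \]
The group $G$ depends only on $M$, $k$ and the linear parts of the maps in the rule.
\item If $\beta$ is determined boundedly, then some right-angled Artin group contains an element whose $\scl$ lies in $\Q+\beta/(2M)$.
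\end{enumerate}
\end{proposition}

\begin{proof}
Put $m=2r+2$, and let
\[ A_1=(\Z^{1+N})^m/\text{diagonal},\qquad A_2=\Z^{1+d}\oplus\Z/M. \]
Define affine maps $\alpha_i\colon\Z^N\to A_1$ and $\alpha_i'\colon\Z^N\to A_2$ as follows. The element $\alpha_i(z)$ is $(1,z)$ in the $i$th factor. For $1\leq j\leq r$ put
\[ \alpha_j'(z)=(1,L_jz),\qquad\alpha_{r+j}'(z)=-(1,L_j'z)\qquad\text{in }\Z^{1+d}. \]
Finally put $\alpha_{m-1}'(z)=k(z)$ and $\alpha_m'(z)=-1$ in $\Z/M$.

These maps come from a packing problem $\mathcal P$. Let $A=B_1\oplus\dots\oplus B_m\oplus A'$, where $B_i=\Z^N$ and $A'$ is a finitely generated free abelian group mapping onto $A_1\oplus A_2$. Extend the maps $A'\to A_h$ to surjections $A\to A_h$, using on $B_i$ the linear part of $\alpha_i$ for $h=1$, and of $-\alpha_i'$ for $h=2$. Let $R_h$ be the kernels. Let $a_i,a_i'\in A'$ lift $\alpha_i(0)$ and $\alpha_i'(0)$. The two families of a sample are then $(\alpha_i(z_{ij}))$ and $(\alpha_i'(z_{ij}))$. The subgroups $R_h$ and $B_i$ do not depend on the constant terms of the maps. So by Proposition \ref{prop:packing}, assertion (1) follows from the equality
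\begin{equation}\label{eq:val}
\val(\mathcal P)=r+2+\frac{1-\beta}M.
\end{equation}

\smallskip
\emph{The lower bound in \eqref{eq:val}.} Let $\nu$ be one of the $\nu_l$, and choose $n$ so that $n\nu$ is integral. List the points of $n\nu$, with multiplicity, as $z_1,\dots,z_n$, and put $z_{ij}=z_j$. The first family splits into $n$ bags. In the second, the entries of types $1,\dots,2r$ contain $rn-n\err(\nu)/2$ disjoint cancelling pairs.

Each entry of type $m-1$ is either $0$, and forms a bag alone, or is $1$, and forms a bag with one entry of type $m$. The remaining entries of type $m$ form $\lfloor n(1-\nu(k=1))/M\rfloor$ bags. Add these counts, divide by $n$, and let $n\to\infty$ and then $l\to\infty$.

\smallskip
\emph{The upper bound in \eqref{eq:val}.} Take a sample of size $n$ and two packings. A bag in $A_1$ has equally many entries of each type, and the sum of the labels is the same for each type. Call it \emph{good} if it has one entry of each type; its labels then all agree. Suppose there are $n-n'$ good bags, and let $\nu$ be the counting measure of their labels. Every other bag uses at least two of the remaining $n'$ entries of type $1$. So the first packing has at most
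\begin{equation}\label{eq:count1}
n-n'/2
\end{equation}
bags.

By splitting bags, we may assume that each bag in $A_2$ uses only types $1,\dots,2r$, or only types $m-1$ and $m$. A bag of the first sort has equally many entries with first coordinate $1$ and $-1$. If $rn-u$ of these bags have size two, then the number of bags of this sort is at most
\begin{equation}\label{eq:count2}
rn-u/2.
\end{equation}
The counting measures of $(L_iz_{ij})$ and $(L_i'z_{r+i,j})$, for $i\leq r$ and $j\leq n$, are at $\ell^1$ distance at most $2u$. They differ from $\sum(L_i)_*\nu$ and $\sum(L_i')_*\nu$ by measures of mass $rn'$. Hence $\err(\nu)\leq2u+2rn'$.

To count bags of the second sort, give each entry of type $m$ the weight $1/M$. Give an entry of type $m-1$ the weight $1-1/M$ if its label has $k=1$, and the weight $1$ otherwise. We check that every bag has weight at least $1$. This is clear if it has an entry of weight $1$, or two entries of type $m-1$. If its only entry of type $m-1$ has $k=1$, it also has an entry of type $m$. If it has no entry of type $m-1$, it has at least $M$ of type $m$. So the number of these bags is at most the total weight, which is at most
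\begin{equation}\label{eq:count3}
n+\frac{n-\nu(k=1)}M.
\end{equation}

By Definition \ref{def:determine}(a), $\nu(k=1)\geq\beta(n-n')-2Cu-2Crn'$. Adding \eqref{eq:count1}--\eqref{eq:count3}, the score is at most
\[ n\Bigl(r+2+\frac{1-\beta}M\Bigr)-n'\Bigl(\frac12-\frac{\beta+2Cr}M\Bigr)-u\Bigl(\frac12-\frac{2C}M\Bigr). \]
The last two brackets are non-negative by the choice of $M$. This proves \eqref{eq:val}, and hence (1).

\smallskip
\emph{Proof of} (2). We construct a packing problem $\mathcal P'$ with the same value, in which $R_1=R_2=0$ and each $B_i$ is a coordinate subgroup. Proposition \ref{prop:packing} then applies and gives a right-angled Artin group.

Let $\Lambda=(\Z^{1+N})^m$. Let $b_i$ be the first basis vector of its $i$th factor, and $B_i=\Z^N$ the span of the other basis vectors of that factor. There are homomorphisms $\pi_h\colon\Lambda\to A_h$ with $\pi_1(b_i+z)=\alpha_i(z)$ and $\pi_2(b_i+z)=\alpha_i'(z)$ for $z\in B_i$. By Dickson's lemma, the monoid of non-negative vectors in $\ker\pi_h$ is generated by a finite set $\Omega_h$ of non-zero vectors.

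For $\mathcal P'$ take $A=\Lambda\oplus\Z o$, where $o$ is a new basis vector. Its first $m$ types have subgroups $B_i$, with $a_i=b_i$ and $a_i'=-b_i$. For each $\omega\in\Omega_1$ add $K$ types with $(B,a,a')=(0,-\omega,o)$. For each $\omega\in\Omega_2$ add $K$ types with $(B,a,a')=(0,o,\omega)$. We choose $K$ below.

No bag contains an entry $o$. No bag consists only of entries $-\omega$, or only of entries $\omega$. Applying $\pi_h$, we see that the entries of the first $m$ types in any bag form a bag for $\mathcal P$. Thus $\val(\mathcal P')\leq\val(\mathcal P)$.

Conversely, take the samples used for the lower bound, whose labels now lie in $\N^N$. For a bag of $\mathcal P$ in $A_h$, the sum $x$ of the corresponding vectors $b_i+z_{ij}$ is a non-negative vector in $\ker\pi_h$. So it is a sum of at most $\|x\|_1$ elements of $\Omega_h$, and the bag can be completed to a bag of $\mathcal P'$ with that many new entries. For each $h$ the total number needed is at most $mn(1+\int\|z\|_1\,d\nu_l)$. This is at most $Kn$ for all $l$ if $K$ is large, and $Kn$ copies of each new entry are available. Thus $\val(\mathcal P')\geq\val(\mathcal P)$.
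\end{proof}

\subsection*{Right-angled Artin groups}

\begin{theorem}\label{thm:raag}
There is a right-angled Artin group containing an element whose $\scl$ is a quadratic irrational, and one containing an element whose $\scl$ is transcendental.
\end{theorem}

\begin{proof}
Fix $d\geq1$. Let $W_n(x)$ be the number of nearest-neighbor walks of length $n$ from $0$ to $x$ in $\Z^d$, and put
\[ f(x)=\sum_{n\geq0}(2d+1)^{-n-1}W_n(x). \]
This function is non-negative, has sum $1$ and finite first moment, and satisfies
\begin{equation}\label{eq:green}
(2d+1)f(x)-\sum_{i=1}^d\bigl(f(x+\mathbf e_i)+f(x-\mathbf e_i)\bigr)=\begin{cases}1&x=0,\\0&x\neq0,\end{cases}
\end{equation}
where the $\mathbf e_i$ are the standard basis vectors.

Use coordinates $(x^+,x^-,k)$ on $\Z^d\times\Z^d\times\Z$, and write $x=x^+-x^-$. Consider the two rules
\begin{gather*}
\{\underbrace{x,\dots,x}_{2d+1}\}\approx\{x+\mathbf e_1,\,x-\mathbf e_1,\dots,x+\mathbf e_d,\,x-\mathbf e_d,\,0\},\\
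\{(k,x),\,(1-k,0)\}\approx\{(0,0),\,(1,x)\}.
\end{gather*}
Let $\err_1$ and $\err_2$ be their errors. Testing the first against $f$ gives $\nu(x=0)\leq f(0)|\nu|+\err_1(\nu)$. Test the second against the indicator of the set of pairs $(k,x)$ with $k\neq1$ and $x\neq0$. It vanishes on the right side, so $\nu(k\neq1,\,x\neq0)\leq\err_2(\nu)$. Therefore
\[ \nu(k=1)\geq(1-f(0))|\nu|-\err(\nu). \]

Now let $x$ have distribution $f$, let $x^\pm$ be its positive and negative parts, and let $k$ be $0$ if $x=0$ and $1$ otherwise. This distribution satisfies both rules exactly, the first by \eqref{eq:green}. Approximate it in $\ell^1$ by finitely supported rational probability measures on its support, keeping the first moment bounded. We conclude that the rules boundedly determine $1-f(0)$, with constant $1$.

For $d=1$ and $d=2$ respectively,
\[ f(0)=\frac13\sum_n\binom{2n}n9^{-n}=\frac1{\sqrt5},\qquad f(0)=\frac15\sum_n\binom{2n}n^225^{-n}=\frac{2\,\mathrm K(4/5)}{5\pi}, \]
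where $\mathrm K(4/5)$ is the complete elliptic integral of the first kind with modulus $4/5$. By Schneider's theorem \cite{Schneider}, a non-zero period of an elliptic curve over $\overline\Q$, divided by $\pi$, is transcendental. So the second number is transcendental. Apply Proposition \ref{prop:rule}(2).
\end{proof}

\section{The spectrum theorem}

\subsection*{Checking Diophantine equations}

Rules are affine, but we will use them to check multiplication. The idea is that the affine group of $\Z^2$ has finite orbits modulo any positive integer, yet has no almost invariant probability measures on the plane. The second fact is von Neumann's paradox \cite{vN}, and the same contrast underlies Margulis's expanders \cite{Margulis}. Let
\[ \gamma_1(x)=(x_1+x_2,x_2),\qquad\gamma_2(x)=(x_1,x_1+x_2),\qquad\gamma_3(x)=(x_1+1,x_2). \]

\begin{lemma}\label{lem:paradox}
If $\mu$ is a finitely supported measure on $\Q^2$ and $\|(\gamma_i)_*\mu-\mu\|_1\leq\epsilon$ for $i=1,2,3$, then $|\mu|\leq14\epsilon$.
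\end{lemma}

\begin{proof}
Applying $\gamma_i^{\pm1}$ changes the measure of any set by at most $\epsilon$. Let $Q_\pm=\{\pm x_1x_2>0\}$. The sets $\gamma_1^{\pm1}Q_\pm$ and $\gamma_2^{\pm1}Q_\pm$ are disjoint subsets of $Q_\pm$, so $\mu(Q_\pm)\leq2\epsilon$. Each coordinate axis, with the origin removed, is mapped into $Q_+$ by $\gamma_1$ or $\gamma_2$, and so has measure at most $3\epsilon$. The origin is mapped into one of these sets by $\gamma_3$, and so has measure at most $4\epsilon$.
\end{proof}

\begin{proposition}\label{prop:dioph}
Let $S\subset\N^n$ be recursively enumerable. There is a rule on some $\Z^N$, $N\geq n$, with the following properties, where $\pi\colon\Z^N\to\Z^n$ is the projection to the first $n$ coordinates.
\begin{enumerate}
\item For each $v\in S$ there is a rational probability measure $\nu_v$ on $\pi^{-1}(v)$ with $\err(\nu_v)=0$.
\item Every measure satisfies $\nu(\pi\notin S)\leq42\err(\nu)$.
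\end{enumerate}
\end{proposition}

\begin{proof}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Davis}, $S$ is the projection of the set of solutions in $\N$ of a polynomial equation with integer coefficients. Add equations expressing each variable as a sum of four squares, and introduce a variable for each monomial. We obtain a finite system in variables $y=(v,\dots)$, consisting of affine equations and equations $y_iy_j=y_l$. Every \emph{integer} solution has $v\in S$, and every $v\in S$ extends to a solution in $\N$.

Write an affine equation as $1\cdot b=0$, and write $y_iy_j=y_l$ as $(y_i+1)y_j=y_l+y_j$. Every equation now has the form
\[ ab=c, \]
where $a,b,c$ are affine functions of $y$, and $a\geq1$ when $y$ is non-negative.

Write $\gamma_i(x)=X_ix+\delta_i$ with $X_i$ linear. Each $\gamma_i$ changes only one coordinate; let $\mathbf f_i$ be the corresponding basis vector. For each equation $ab=c$ introduce new variables $\xi,\eta\in\Z^2$ and $\zeta_i,\zeta_i'\in\Z$, and for $i=1,2,3$ impose the rules
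\begin{gather}
\{(y,\zeta_i,\zeta_i'),\ (y,a-\zeta_i,c-\zeta_i')\}\approx\{(y,0,0),\ (y,a,c)\},\label{eq:carry}\\
\{(y,\xi,\eta)\}\approx\{(y,\ X_i\xi+\delta_i-\zeta_i\mathbf f_i,\ X_i\eta+b\delta_i-\zeta_i'\mathbf f_i)\}.\label{eq:move}
\end{gather}
All the maps here are affine.

To prove (1), extend $v$ to a non-negative solution $y$. Independently for each equation, take $\xi$ uniformly distributed in $I=\{0,\dots,a-1\}^2$, and put $\eta=b\xi$. Choose $\zeta_i\in\{0,a\}$ so that $\gamma_i(\xi)-\zeta_i\mathbf f_i\in I$, and put $\zeta_i'=b\zeta_i$. Then $(\zeta_i,\zeta_i')$ is $(0,0)$ or $(a,c)$, so \eqref{eq:carry} holds exactly. The right side of \eqref{eq:move} is $(y,\xi',b\xi')$, where $\xi'$ is the reduction of $\gamma_i(\xi)$ modulo $a$. Since $\xi\mapsto\xi'$ permutes $I$, this rule also holds exactly.

To prove (2), fix one equation, and let $\epsilon$ be the total error of its six rules. Let $\nu'$ be the restriction of $\nu$ to the set where $ab\neq c$, which is a condition on $y$ alone. On that set define
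\[ \Phi(y,\xi,\eta)=\frac{c\,\xi-a\,\eta}{c-ab}\in\Q^2,\qquad\mu=\Phi_*\nu'. \]
The value of $\Phi$ on the right side of \eqref{eq:move} is
\[ X_i\Phi(y,\xi,\eta)+\delta_i+\frac{a\zeta_i'-c\zeta_i}{c-ab}\,\mathbf f_i. \]
This equals $\gamma_i(\Phi(y,\xi,\eta))$ whenever $(\zeta_i,\zeta_i')\in\{(0,0),(a,c)\}$. Testing \eqref{eq:carry} against the indicator of the failure of this last condition shows that it fails on a set of measure at most $\epsilon$.

Restriction and pushforward do not increase the $\ell^1$ norm. So \eqref{eq:move} gives $\|(\gamma_i)_*\mu-\mu\|_1\leq\epsilon+2\epsilon$. By Lemma \ref{lem:paradox}, $|\nu'|=|\mu|\leq42\epsilon$. If $\pi\notin S$ then some equation fails, so summing over the equations proves (2).
\end{proof}

\subsection*{Right-computable values}

\begin{theorem}[Spectrum theorem]\label{thm:spectrum}
There are a star group $G$ and a number $\alpha_0$ such that every right-computable $\alpha\geq\alpha_0$ equals $\scl(g)$ for some $g\in[G,G]$. No algorithm computes $\scl$ on $[G,G]$ to within an error of $1$.
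\end{theorem}

\begin{proof}
Let $(W_e)_{e\in\N}$ be a standard enumeration of the recursively enumerable subsets of $\Q\cap[0,1/2]$, and put $\beta_e=\inf(W_e\cup\{1/2\})$. Every right-computable number in $[0,1/2]$ is some $\beta_e$. The set
\[ S=\Bigl\{(j,q,x,x',k)\in\N^5\Bigm| x,x'<q,\ \ k\leq1,\ \ k+\frac{x'-x}q>\beta_j\Bigr\} \]
is recursively enumerable. Fix $e$. To the rule given by Proposition \ref{prop:dioph} for $S$, add the two rules
\[ \{j\}\approx\{e\},\qquad\{(q,x)\}\approx\{(q,x')\}. \]
We claim that the combined rule determines $\beta_e$ with constant $87$.

Let $\nu$ be a measure, and let $Y$ be the set where $\pi\in S$ and $j=e$. Its complement has measure at most $43\err(\nu)$. Let $\varphi(q,x)=x/q$ if $0\leq x<q$, and $\varphi(q,x)=0$ otherwise. Using the definition of $S$ and then testing the last rule against $\varphi$, we find
\begin{align*}
\nu(k=1)\geq\int_Yk\,d\nu&\geq\beta_e\,\nu(Y)+\int_Y\bigl(\varphi(q,x)-\varphi(q,x')\bigr)\,d\nu\\
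&\geq\beta_e|\nu|-2\nu(\Z^N\setminus Y)-\err(\nu)\ \geq\ \beta_e|\nu|-87\err(\nu).
\end{align*}
This is condition (a) of Definition \ref{def:determine}.

For condition (b), take positive integers $p,q$ with $\beta_e<p/q<1$. For $0\leq x<q$ write $x+p=kq+x'$ with $0\leq x'<q$. Then $v_x=(e,q,x,x',k)$ lies in $S$. The average of the measures $\nu_{v_x}$ has error zero, since $x\mapsto x'$ is a permutation. It gives mass $p/q$ to $\{k=1\}$. Letting $p/q$ decrease to $\beta_e$ proves the claim.

The parameter $e$ occurs only in a constant term. So Proposition \ref{prop:rule}(1) gives a single star group $G$, positive rational numbers $\rho$ and $\kappa$, and a computable sequence $w_e\in[G,G]$ with
\[ \scl(w_e)=\rho+\kappa\beta_e. \]
Hence every right-computable number in $[\rho,\rho+\kappa/2]$ is some $\scl(w_e)$. If $\alpha$ is right-computable and large enough, then $\alpha/n$ lies in this interval for some integer $n\geq1$, and $\alpha=\scl(w_e^n)$ for some $e$.

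Finally, from a Turing machine we can compute an index $e$ such that $W_e=\{0\}$ if the machine halts, and $W_e=\emptyset$ if not. Fix an integer $n>4/\kappa$. The two possible values of $\scl(w_e^n)$ differ by more than $2$. So an algorithm approximating scl to within $1$ would solve the halting problem.
\end{proof}

\subsection*{Finitely presented groups and simplicial volume}

We use the following facts about the $\ell^1$--seminorm on real homology, all from \cite{HL}.
\begin{itemize}
\item For an integral class $x$ of degree two, $\|x\|_1$ is the infimum of $-2\chi^-(\Sigma)/|n|$ over closed oriented surfaces $\Sigma$ representing $nx$, $n\neq0$ (Section 2).
\item If $\Sigma_2$ is the closed surface of genus two, then $\|x\times[\Sigma_2]\|_1=6\|x\|_1$ (Theorem E).
\item The seminorm of an integral class of degree four in a finitely presented group is the simplicial volume of a closed connected oriented $4$--manifold (normed Thom realization, Section 8).
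\end{itemize}

\begin{theorem}\label{thm:classification}
For a real number $\alpha\geq0$ the following are equivalent:
\begin{enumerate}
\item $\alpha$ is right-computable;
\item $\alpha$ is the $\scl$ of an element of a finitely presented group;
\item $\alpha$ is the $\scl$ of an element of a $\mathrm{CAT}(0)$ group;
\item $\alpha$ is the simplicial volume of a closed connected oriented $4$--manifold.
\end{enumerate}
\end{theorem}

\begin{proof}
CAT(0) groups are finitely presented, so (3) implies (2). By \cite{Heuer}, (2) implies (1), and by \cite{HL:trans}, (4) implies (1). The value $0$ is realized by the identity element and by $S^4$. So let $\alpha>0$ be right-computable.

\smallskip
\emph{Proof of} (3). Let $G$ be as in Theorem \ref{thm:spectrum}. Choose an integer $n$ with $n\alpha\geq\alpha_0$, and $g\in[G,G]$ with $\scl(g)=n\alpha$. The wreath product $W=G^n\rtimes\Z/n$ acts geometrically on a product of $n$ copies of a CAT(0) space. Let $z=(g,1,\dots,1)\in[W,W]$. Its $n$ translates under $\Z/n$ commute, and the diagonal is a retract of $G^n$. So \eqref{eq:index} gives
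\[ \scl_W(z)=\tfrac1n\scl_{G^n}\bigl((g,\dots,g)\bigr)=\tfrac1n\scl_G(g)=\alpha. \]

\smallskip
\emph{Proof of} (4). Choose $W$ and $z$ as above, but with $\scl(z)=\alpha/48$. We follow the doubling construction of \cite[Theorem D]{HL}. It is stated there for groups with trivial second real homology, so we check that it applies to $W$.

In the star group $G$, the maps $H_1(B_j)\to H_1(B_j\times\langle t_j\rangle)$ are injective. By Mayer--Vietoris, $H_2(G;\R)$ is spanned by classes from the abelian vertex groups, and hence by tori. The same holds for $H_2(G^n;\R)$ by the K\"unneth formula, and so for its quotient $H_2(W;\R)$. Thus the seminorm vanishes on $H_2(W;\R)$.

The element $z$ has infinite order. Join two copies of a $K(W,1)$ by an annulus attached along $z$ at both ends. The result is a classifying space for the finitely presented group $\Gamma=W*_{\langle z\rangle}W$. As $z\in[W,W]$, there is a class $x\in H_2(\Gamma;\Z)$ whose Mayer--Vietoris boundary is the core circle of the annulus. We claim that $\|x\|_1=8\scl(z)$.

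Let $S$ be an admissible surface for $z$ of degree $l$, without disks or spheres. Its double represents $\pm lx$ up to classes from the two copies of $W$, which have seminorm zero. So $l\|x\|_1\leq-4\chi(S)$, and $\|x\|_1\leq8\scl(z)$.

Conversely, let a closed surface $\Sigma$ represent $lx$. Make it transverse to the core circle, compress along the preimage curves of degree zero, and discard spheres. This does not increase $-\chi^-(\Sigma)$. The remaining curves cut $\Sigma$ into two surfaces, one on each side, which are admissible for $z$ of degree $|l|$ when suitably oriented. Neither has a disk component, because $z$ has infinite order. So $-\chi(\Sigma)\geq4|l|\scl(z)$, and $\|x\|_1\geq8\scl(z)$.

The integral class $x\times[\Sigma_2]$ of the finitely presented group $\Gamma\times\pi_1(\Sigma_2)$ therefore has seminorm $48\scl(z)=\alpha$. Normed Thom realization gives the required manifold.
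\end{proof}

\begin{remark}
The measures in Proposition \ref{prop:dioph} come with no bound on their first moments, so Proposition \ref{prop:rule}(2) does not apply to them. We do not know whether scl is computable in right-angled Artin groups.
\end{remark}

\end{document}
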